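\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\II}{\mathbb I}
\newcommand{\e}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bh}{\mathbf h}
\newcommand{\bg}{\mathbf g}
\DeclareMathOperator{\ex}{ex}

\title{The sharp exponent for point sets avoiding near-integer distances}
\author{Claude}
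\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N_d(X,\delta)$ be the largest number of points in a ball of radius $X$ in $\R^d$ whose pairwise distances all stay at least $\delta$ away from the integers. Erd\H{o}s and S\'ark\"ozy asked how its growth depends on $d$. We prove that
\[N_d(X,\delta)\leq C_{d,\delta,\e}X^{1+\e}\]
for every $d$ and every $\e>0$. The previous upper bounds had exponent at least $(d-1)/2$. By a construction of Goenka and Moore, the exponent $1$ is sharp for all $d\geq4$ and small $\delta$.

More generally, the distances of a separated set with $X^{1+\e}$ points become dense modulo one. In dimension three, we also prove a linear upper bound.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Point sets avoiding near-integer distances}
Let $d\geq1$ and $0<\delta<1/2$, and write $\|r\|$ for the distance from $r\in\R$ to $\Z$. Denote by $N_d(X,\delta)$ the largest cardinality of a set $P$ in the closed ball of radius $X$ in $\R^d$ such that
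\[\big\|\,|a-a'|\,\big\|\geq\delta\qquad\text{for all distinct }a,a'\in P.\]
We determine the exponent of growth of this quantity as $X\to\infty$.

The planar problem is due to Erd\H{o}s; see \cite{EG}. S\'ark\"ozy \cite{Sar} proved that $N_2(X,\delta)=o(X)$, and that $N_2(X,\delta)\gtrsim_\delta X^{1/2-\e}$ when $\delta$ is small in terms of $\e$. Konyagin \cite{Kon} then obtained $N_2(X,\delta)\lesssim_\delta X^{1/2}$. Erd\H{o}s and S\'ark\"ozy asked how rapidly $N_d(X,\delta)$ increases with the dimension, and whether it is ever superlinear in $X$; see \cite[Question 1.1]{GM}.

The best bounds in higher dimensions are those of Goenka and Moore \cite{GM}. Extending Konyagin's method, they showed that
\[
N_d(X,\delta)\lesssim_{d,\delta}
\begin{cases}
X^{d/2},&d\equiv3\pmod4,\\
X^{(d-1)/2}\log X,&d\equiv0\pmod4,\\
X^{(d-1)/2},&\text{otherwise}.
\end{cases}
\]
They also constructed examples giving
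\begin{equation}\label{eq:GM}
N_3(X,\delta)\gtrsim_\delta X^{1-\e}\quad(\delta\leq\delta_0(\e)),\qquad N_4(X,\delta)\gtrsim_\delta X\quad(\delta\leq\delta_0).
\end{equation}
We prove that the exponent in these examples is the correct one in every higher dimension.

\begin{theorem}\label{thm:main}
Let $d\geq1$, $0<\delta<1/2$ and $\e>0$. Then $N_d(X,\delta)\leq C_{d,\delta,\e}X^{1+\e}$ for all $X\geq1$.
\end{theorem}

Since $N_d$ is nondecreasing in $d$, Theorem \ref{thm:main} and \eqref{eq:GM} give the following.

\begin{corollary}
There is $\delta_0>0$ such that, for all $d\geq4$ and $0<\delta\leq\delta_0$,
\[\lim_{X\to\infty}\frac{\log N_d(X,\delta)}{\log X}=1.\]
\end{corollary}

\begin{remark}
This answers the question of Erd\H{o}s and S\'ark\"ozy at the level of exponents. We do not decide whether $N_d(X,\delta)/X$ can be unbounded when $d\geq4$. The proof uses compactness and gives no value for $C_{d,\delta,\e}$.
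\end{remark}

\subsection{Distances modulo one}
The location of the forbidden interval plays no role in the argument.

\begin{theorem}\label{thm:dense}
Let $d\geq1$, $\e>0$, and let $I\subset\R$ be a nonempty open interval. If $X$ is sufficiently large, then every $1$-separated set of at least $X^{1+\e}$ points in a ball of radius $X$ in $\R^d$ contains distinct points $a,a'$ with $|a-a'|\in I+\Z$.
\end{theorem}

The integer points of a line show that the exponent cannot be lowered. Theorem \ref{thm:main} is the case $I=(-\delta,\delta)$, because a $\delta$-separated set has a $1$-separated subset of proportion $\gtrsim_d\delta^d$.

The proof begins as in Vinogradov's method for exponential sums \cite[Chapter 8]{IK}. After a Taylor expansion, one has to show that sums of the moment vectors $(b^\alpha)_\alpha$ nearly fill a box. As in Linnik's approach to the mean value theorem, we do this by passing through successively smaller balls. Our points form an arbitrary sparse set, and the gain at each scale comes from Bourgain's theorem on multiplicative convolutions \cite{Bou}. A further difficulty is that the points may lie close to a plane, with irregular transverse coordinates that still affect the distances modulo one. We remove these coordinates by an elimination procedure.

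\subsection{A linear bound in three dimensions}
When $d=3$, a variant of the positivity argument of \cite{Kon,GM} removes the factor $X^\e$.

\begin{theorem}\label{thm:three}
For $X\geq1$ and $0<\delta<1/2$, one has $N_3(X,\delta)\leq C\delta^{-3}X$, where $C$ is an absolute constant.
\end{theorem}

Section \ref{sec:background} fixes notation and states the results that we quote. In Section \ref{sec:flat}, we reduce Theorem \ref{thm:dense} to sets lying near planes. Section \ref{sec:moments} contains the main estimate for moments, and Section \ref{sec:elim} deals with the transverse coordinates. Theorems \ref{thm:dense} and \ref{thm:three} are proved in Sections \ref{sec:proof} and \ref{sec:three}.

\section{Background on uniform sets and approximate groups}\label{sec:background}

\subsection{Asymptotic notation and uniform sets}
We work along a sequence $X=X_k\to\infty$ and fix a nonprincipal ultrafilter on the indices $k$. Points, sets and measures may depend on $k$. Exponents, degrees and dimensions are \emph{fixed}, that is, independent of $k$. Limits in $k$ are taken along the ultrafilter, and statements are required to hold on a set of indices belonging to it. For $Y>0$, put
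\[\ex Y=\lim_k\frac{\log Y}{\log X}.\]
We write $Y\lessapprox Z$ if $\ex(Y/Z)\leq0$, and $Y\approx Z$ if $\ex(Y/Z)=0$. An estimate valid for every sequence of choices of a parameter is uniform in that parameter, as one sees by making a nearly worst choice for each $k$.

A subset $P'$ of a finite set $P$ is \emph{large} if $\#P'\approx\#P$. Suppose that we are given countably many functions $Y_i:P\to[X^{-C_i},X^{C_i}]$. Then there is a large subset on which each $\ex Y_i(b)$ is independent of $b$. To find it, sort the points by the dyadic sizes of $Y_1,\dots,Y_r$, and let $r\to\infty$ slowly with $k$. We refer to this as \emph{pigeonholing}.

For $P\subset\R^d$, write
\[P(b,u)=\{b'\in P:|b'-b|\leq X^{-u}\}.\]
We call $P$ \emph{uniform}, with branching function $f$, if
\[\#P(b,u)\approx X^{-f(u)}\#P\qquad(b\in P,\ 0\leq u\leq1).\]
The function $f$ is nondecreasing and $d$-Lipschitz. Every $X^{-1}$-separated subset of the unit ball has a large uniform subset. This is the usual regularization (see, e.g., \cite{KS}): at the dyadic scales nearest to $X^{-i/r}$, for $i=r,\dots,0$, keep the cubes whose cardinalities lie in the dyadic range carrying the most points, and let $r\to\infty$ slowly.

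If $P$ is uniform, a \emph{$u$-piece} is a large subset of some $P(b,u)$ with $b\in P$.

\begin{lemma}\label{lem:piece}
Let $P'$ be a $u$-piece and $u\leq u'\leq1$. Then $P'(b,u')$ is a $u'$-piece for all $b$ in a large subset of $P'$.
\end{lemma}

\begin{proof}
By uniformity, $P'$ can be split into $N\lessapprox X^{f(u')-f(u)}$ cells of diameter at most $X^{-u'}$. Keep the cells with at least $\#P'/(2N)$ points.
\end{proof}

\subsection{Approximate groups}
Write $\Sigma_pG$ for the $p$-fold sumset of $G$, and $|G|$ for its Lebesgue measure. Let $[U:G]=\ex N$, where $N$ is the least number of translates of $G$ needed to cover $U$. An \emph{approximate group} is an open symmetric subset $G$ of a Euclidean space such that $[G+G:G]=0$, and such that $G$ lies between the balls of radii $X^{-C}$ and $X^C$ about the origin for some fixed $C$. Symmetric convex sets with these bounds are examples. We put
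\[G\wedge H=(G+G)\cap(H+H).\]

\begin{lemma}\label{lem:calc}
Let $G,H$ be approximate groups. Then so are $G+H$, $G\wedge H$ and the coordinate projections of $G$. Moreover,
\begin{gather*}
[U+U':G]\leq[U:G]+[U':G],\qquad[U:G]\leq[U:H]+[H:G],\\
[U:G\wedge H]\leq[U:G]+[U:H],\\
[G:H]=\ex|G+H|-\ex|H|=\ex|G|-\ex|G\wedge H|.
\end{gather*}
In particular, if $H'\supset H$ is another approximate group, then
\begin{equation}\label{eq:chain}
[G:H]=[G:H']+[G\wedge H':H].
\end{equation}
\end{lemma}

\begin{proof}
The first two inequalities are immediate. The third holds because the intersection of a translate of $G$ with a translate of $H$ lies in a translate of $G\wedge H$. The first assertion follows.

Clearly $\ex|G+H|\leq[G:H]+\ex|H|$. For the converse, take a maximal disjoint family of translates $g+H$ with $g\in G$. The corresponding translates of $H+H$ cover $G$; this is Ruzsa's covering argument. The last equality follows on replacing $H$ by $G\wedge H$, since $[G:G\wedge H]=[G:H]$.
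\end{proof}

We use these rules without further mention. We also need the weighted Balog--Szemer\'edi--Gowers theorem; see \cite{BG} and the treatment of the Bourgain--Gamburd method in \cite{Tao}.

\begin{theorem}\label{thm:BSG}
Let $\lambda$ be a finitely supported symmetric probability measure on an abelian group, and suppose that $\|\lambda*\lambda\|_2\geq K^{-1}\|\lambda\|_2$, where $K\geq2$. Then there is a symmetric set $H\ni0$ such that $\#H\leq K^C\|\lambda\|_2^{-2}$, the set $H+H$ is covered by $K^C$ translates of $H$, and some translate of $H$ has $\lambda$-measure at least $K^{-C}$. Here $C$ is absolute.
\end{theorem}

\begin{lemma}\label{lem:group}
Let $b\mapsto\tilde b$ map a finite set $P$ into a bounded part of $X^{-2}\Z^N$. Then there are a large subset $P'\subset P$, a fixed integer $p$, and an approximate group $G\supset(-X^{-2},X^{-2})^N$ with the following properties:
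\begin{itemize}
\item[(i)] $\tilde b-\tilde b'\in G$ for all $b,b'\in P'$.
\item[(ii)] If $b_i,b_i'$ are independent and uniformly distributed in $P'$, then $Z=\sum_{i=1}^p(\tilde b_i-\tilde b_i')$ takes each value with probability $\lessapprox X^{1-2N}/|G|$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\nu$ be the law of $\tilde b$ for uniform $b\in P$, and let $\check\nu$ be its reflection. The numbers $\rho_p=-\ex\|\nu^{*p}\|_2^2$ increase to a limit $\rho\leq2N$. If $q\to\infty$ slowly enough, then $\lambda=(\nu*\check\nu)^{*q}$ satisfies $\|\lambda\|_2^2\approx\|\lambda*\lambda\|_2^2\approx X^{-\rho}$. Theorem \ref{thm:BSG} gives $H$ with $\#H\lessapprox X^\rho$. Since $\lambda$ is an average of translates of $\nu$, a large subset $P'$ is mapped into one translate of $H$.

Let $G$ be the sum of $(-X^{-2},X^{-2})^N$ and the part of $H+H$ in the ball of radius $X$. This is an approximate group satisfying (i), and $|G|\lessapprox X^{\rho-2N}$. For fixed $p$, the point probabilities of $Z$ are $\lessapprox\|\nu^{*p}\|_2^2\approx X^{-\rho_p}$. Choose $p$ with $\rho_p\geq\rho-1$.
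\end{proof}

\subsection{Sums of products}
Write $e(x)=e^{2\pi ix}$. The following is \cite[Theorem 6]{Bou}; see also \cite{OSS}.

\begin{theorem}[Bourgain]\label{thm:Bourgain}
For each $\sigma>0$ there are $\e_0>0$ and $j_0\in\mathbb N$ such that the following holds for small $\rho>0$. If a probability measure $\mu$ on $[-1,1]$ gives mass less than $r^\sigma$ to every interval of radius $r\in[\rho,\rho^{\e_0}]$, then
\[\Big|\int e(\xi x_1\cdots x_{j_0})\,d\mu(x_1)\cdots d\mu(x_{j_0})\Big|\leq\rho^{\e_0}\qquad(\rho^{-1}\leq|\xi|\leq2\rho^{-1}).\]
\end{theorem}

\begin{lemma}\label{lem:sp}
For each $\kappa>0$ there are integers $j_0,n_0$ with the following property. Let $w>0$, and let $\mu$ be a probability measure on a finite set $C\subset[-L,L]$, where $1\leq L\lessapprox1$. Suppose that intervals of length $X^{-w'}$ have mass $\lessapprox X^{-\kappa w'}$ whenever $0<w'\leq w$. Then the $X^{-w}$-neighborhood of the set of sums of $n_0$ products of $j_0$ elements of $C$ has measure $\approx1$.
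\end{lemma}

\begin{proof}
We may rescale so that $L=1$. Apply Theorem \ref{thm:Bourgain} with $\sigma=\kappa/2$, and take $n_0\geq1/\e_0$. Let $\nu$ be the law of the random sum of products. For each fixed $\lambda>0$, we have $|\widehat\nu(\xi)|\leq|\xi|^{-1}$ when $X^\lambda\leq|\xi|\leq X^w$. Hence $\int_{|\xi|\leq X^w}|\widehat\nu|^2\lessapprox1$. By Plancherel and Cauchy--Schwarz, the support of $\nu$ meets $\gtrapprox X^w$ disjoint intervals of length $X^{-w}$.
\end{proof}

\section{Reduction to flat configurations}\label{sec:flat}

\begin{definition}
Let $P$ be uniform and let $V$ be an affine subspace. A number $u\in(0,1)$ is \emph{$\kappa$-regular} for $(P,V)$ if, for every sufficiently small fixed $w>0$,
\begin{equation}\label{eq:regular}
\#\{b'\in P(b,u):|\theta\cdot b'-c|\leq X^{-u-w}\}\lessapprox X^{-\kappa w}\#P(b,u)
\end{equation}
for all $b\in P$, all $c\in\R$ and all unit vectors $\theta$ parallel to $V$.
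\end{definition}

Note that \eqref{eq:regular} remains true with any $u$-piece in place of $P(b,u)$.

\begin{proposition}\label{prop:flat}
Suppose that Theorem \ref{thm:dense} fails for some $d,\e,I$. Then there are a sequence $X\to\infty$, uniform sets $B\subset A\subset\R^d$ with $0\in B$, coordinate subspaces $W=\R^m\subset V=\R^{m'}$ with $1\leq m<m'\leq d$, fixed numbers $t,\kappa\in(0,1)$, and a fixed measurable set $S\subset(0,1)$ such that:
\begin{itemize}
\item[(i)] $X|a-a'|\notin I+\Z$ for all distinct $a,a'\in A$.
\item[(ii)] $A$ lies within $X^{-t}$ of $V$, and $B$ lies within $X^{-t}$ of $W$.
\item[(iii)] Every $u\in S$ is $\kappa$-regular for $(A,V)$ and for $(B,W)$.
\item[(iv)] $|[0,u]\setminus S|=o(u)$ as $u\to0$.
\end{itemize}
\end{proposition}

Let $P$ be a subset of the unit ball and let $V_0$ be an affine subspace. Consider the $X^{-u-w}$-separated subsets of $P$ that lie in a ball of radius $X^{-u}$ and within $X^{-u-w}$ of some $m$-plane contained in $V_0$. Let $L_m(u,w)$ be their largest cardinality, and put
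\[s_m(u)=\limsup_{w\to0^+}\frac{\ex L_m(u,w)}w.\]
Clearly $s_0(u)\leq0$.

\begin{lemma}\label{lem:minimal}
Let $\sigma\geq0$, and let $S\subset(0,1)$ be a measurable set all of whose points are density points. Suppose that $s_{m_0}(u)>\sigma$ for some $u\in S$. Then there are a plane $V\subset V_0$ with $1\leq\dim V\leq m_0$, numbers $u_1,\kappa\in(0,1)$, a uniform set $P'\subset P$ within $X^{-u_1}$ of $V$, and a set $S'\subset S\cap(0,u_1)$ of positive measure with the following property. Each $u\in S'$ is $\kappa$-regular for $(P',V)$, and the branching function of $P'$ satisfies $f'(u)>\sigma$.
\end{lemma}

\begin{proof}
Let $m$ be minimal such that $s_m(u_0)>\sigma$ for some $u_0\in S$. Choose $\kappa$ with $s_m(u_0)>\sigma+2\kappa$. Then choose a small $w_1$, and put $u_1=u_0+w_1$, so that
\[\ex L_m(u_0,w_1)>(\sigma+2\kappa)w_1,\qquad|[u_0,u_1]\setminus S|<\kappa w_1/d.\]
Let $P'$ be a large uniform subset of a set realizing $L_m(u_0,w_1)$, and let $V$ be the corresponding plane. We have $f(u_1)-f(u_0)>(\sigma+2\kappa)w_1$ and $f'\leq d$. Hence $f'>\sigma+\kappa$ on a set $S'\subset S\cap(u_0,u_1)$ of positive measure.

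Let $u\in S'$ and $u+w<u_1$. For $P'$, the set on the left of \eqref{eq:regular} lies within $X^{-u-w}$ of boundedly many hyperplanes of $V$. Its proportion in $P'(b,u)$ is therefore
\[\lessapprox L_{m-1}(u,w)X^{f(u)-f(u+w)}.\]
By minimality, $s_{m-1}(u)\leq\sigma$. Thus this proportion is $\lessapprox X^{-\kappa w}$ for small $w$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
Rescale a sequence of counterexamples to the unit ball and pass to a large uniform subset. Its branching function satisfies $f(0)=0$ and $f(1)\geq1+\e$, so $s_d(u)>1$ for some $u$. Lemma \ref{lem:minimal}, with $\sigma=1$ and $V_0=\R^d$, gives a set $A$, a plane $V$ of dimension $m'$, and a set of scales $S'$. Removing a null set, we may assume that $S'$ consists of density points.

For $u\in S'$ and small $w$, each $A(b,u)$ lies within $X^{-u-w}$ of $O(X^w)$ hyperplanes of $V$. The branching function of $A$ has derivative greater than $1$ at $u$. Hence $s_{m'-1}(u)>0$, where now $P=A$ and $V_0=V$. A second application of Lemma \ref{lem:minimal}, with $\sigma=0$, gives $B\subset A$, a plane $W\subset V$ with $1\leq\dim W<m'$, and $S''\subset S'$.

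Let $u^*\in S''$ be a density point. Move a point of $B$ to the origin, translate both planes to pass through it, and rotate. Finally, dilate by $X^{u^*}$ and replace $X$ by $X^{1-u^*}$. A scale $u$ becomes $(u-u^*)/(1-u^*)$, and (i)--(iv) follow for small $t$ and $\kappa$.
\end{proof}

We keep this configuration until the end of Section \ref{sec:proof}. Points of $B$ are written as $b=(x_b,y_b)\in\R^m\times\R^{d-m}$. From now on, pieces are pieces of $B$ contained in the unit ball.

\section{Approximate groups of moments}\label{sec:moments}

For a fixed integer $D$, let $E$ be the algebra $\R[\xi_1,\dots,\xi_m]$ modulo terms of degree greater than $D$, with the Euclidean norm on the coefficients. An element $\omega\in E$ acts on polynomials by $\omega[R]=(\omega(\partial)R)(0)$. Thus $e^{x\cdot\xi}$ represents the moments of the point mass at $x$. Let $\pi_j$ be the projection onto the terms of degree $j$. For $\tau\in\R^{D+1}$, put
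\[\cB_b(\tau)=e^{x_b\cdot\xi}\{\omega\in E:|\pi_j\omega|<X^{-\tau_j}\text{ for }0\leq j\leq D\}.\]
We write $\cB_b(u,h)$ for this box when $\tau_j=h+ju$. It changes only by a bounded factor when $b$ moves by $O(X^{-u})$. Let $\cM(h)$ be the open ball of radius $X^{-h}$ in $E$.

We say that $\omega$ lies \emph{essentially} in a convex set $\cB$ if $\omega\in L\cB$ with $L\lessapprox1$. We call $\omega$ \emph{$u$-localized at $b$} if it lies essentially in $\cB_b(u,0)+\cM(2)$. The following inequality will be used to compare scales:
\begin{equation}\label{eq:interp}
\max(h,ju_1)\geq(1-u/u_1)h+ju\qquad(0<u\leq u_1).
\end{equation}

\begin{proposition}\label{prop:fill}
Let $u_1,\zeta\in(0,1)$, and let $u>0$ be sufficiently small in terms of $u_1,\zeta,m,\kappa,S$. Let $D\geq3/u$ and $0\leq h\leq3/2$. Let $B'$ be a $u$-piece, and let $\Gamma\supset\cM(2)$ be an approximate group in $E$. Suppose that for each $b\in B'$ we are given $\omega_b$, which is $u_1$-localized at $b$, and that
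\[|\omega_b|\approx X^{-h},\qquad[\{\omega_b:b\in B'\}:\Gamma]=0.\]
Then $[\cB_b(u,h):\Gamma]\leq\zeta u^{-m}$ for $b\in B'$.
\end{proposition}

The trivial bound, which uses only $\Gamma\supset\cM(2)$, is $O(u^{-m})$. We first set up the proof and establish three lemmas.

Let $\e\in(0,1/4)$ be small in terms of $\zeta$ and $m$, and put $j_1=\lceil2/u_1\rceil$. Choose $u_2\in S$ with $(4j_1+2)u_2<\e$, and put $j_2=\lceil2/u_2\rceil$. We assume that $u\leq\e^2u_2/2$. The function
\[F(\tau)=\ex|\Gamma\wedge\cB_b(\tau)|\]
is Lipschitz. By pigeonholing its values at rational $\tau$, we may assume that it does not depend on $b\in B'$. Applying Lemma \ref{lem:calc} to $\Gamma\wedge\cB_b(\tau)$ and $\Gamma\wedge\cB_b(\tau')$ gives
\begin{equation}\label{eq:super}
F(\tau)+F(\tau')\leq F(\min(\tau,\tau'))+F(\max(\tau,\tau')).
\end{equation}
Let $\Gamma_b=\Gamma\wedge\cB_b(\tau^*)$, where $\tau^*_j=\min(2,\max(h,ju_2))$. On the rectangle $\Omega=[u,u/\e]\times[h-\e,h+\e]$, define
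\[\Theta(s,r)=[\cB_b(s,r):\Gamma],\qquad\phi(s,r)=[\Gamma_b:\cB_b(s,r)+\cM(2)].\]
Both functions can be expressed through $F$, so they are Lipschitz and independent of $b$. In each variable, $\Theta$ is nonincreasing and $\phi$ is nondecreasing. Since $\Gamma\supset\cM(2)$, only the degrees $j<3/s$ affect $\Theta$. Consequently, almost everywhere,
\begin{equation}\label{eq:trivial}
\Theta\leq C_ms^{-m},\qquad|\partial_r\Theta|\leq C_ms^{-m},\qquad|\partial_s\Theta|\leq\frac3s|\partial_r\Theta|.
\end{equation}

\begin{lemma}\label{lem:seed}
There is $c>0$ such that $\phi(s,h-\e)=0$ and $\phi(s,h+\e)\geq c$ for all $s\in[u,u/\e]$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:interp}, since $hs/u_2\leq\e$.

Suppose that $b,b'\in B'$ satisfy $\rho=|x_b-x_{b'}|\geq X^{-2u_2}$. The moments of $\omega_b$ about $x_b$ of order greater than $j_1$ are $\lessapprox X^{-2}$. Hence $|\omega_b[(x-x_b)^\alpha]|\approx X^{-h}$ for some $|\alpha|\leq j_1$. Let $H$ be the polynomial of degree $2j_1+1$ such that $H-1$ has a zero of order $j_1+1$ at $0$, and $H$ has a zero of order $j_1+1$ at $1$. Put
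\[R(x)=(x-x_b)^\alpha H\big(\rho^{-2}(x-x_b)\cdot(x_{b'}-x_b)\big).\]
Its degree is at most $D$, and its coefficients are $O(X^{\e'})$, where $\e'=(4j_1+2)u_2<\e$. Therefore $|\omega_b[R]|\approx X^{-h}$, while $|\omega_{b'}[R]|\lessapprox X^{\e'-2}$. It follows that $|\omega_b-\omega_{b'}|\gtrapprox X^{-h-\e'}$.

Now choose $b$ such that $B'(b,u_2)$ is a $u_2$-piece. By \eqref{eq:regular}, for some fixed $c>0$ it contains $X^c$ points $b'$ whose projections $x_{b'}$ are $X^{-2u_2}$-separated. The corresponding $\omega_{b'}$ lie essentially in $\cB_b(\tau^*)$, so they are covered by $\lessapprox1$ translates of $\Gamma_b$. No two of them lie in one translate of $\cB_b(s,h+\e)+\cM(2)$. This proves the second claim.
\end{proof}

\begin{lemma}\label{lem:add}
For almost every $(s,r)\in\Omega$, the point $\tau=(r+js)_{j=0}^D$ satisfies
\[\Delta(w):=\sum_j\big(F(\tau)-F(\tau+w\mathbf e_j)\big)-\big(F(\tau)-F(\tau+w\mathbf 1)\big)=o(w)\]
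as $w\to0^+$. Here the $\mathbf e_j$ are the coordinate vectors and $\mathbf 1=\sum_j\mathbf e_j$.
\end{lemma}

\begin{proof}
Let $F^w$ be the mollification of $F$ at scale $w$, using a nonnegative bump function that is positive on $[-2,2]^{D+1}$. By \eqref{eq:super}, its second derivatives satisfy $F^w_{ij}\geq0$ for $i\neq j$. On the plane $\tau=\tau(s,r)$, the chain rule gives
\[\sum_{i,j}(i-j)^2F^w_{ij}(\tau)=2\sum_i(i^2\partial_r-i\partial_s)\big(F^w_i(\tau(s,r))\big).\]
The first derivatives $F^w_i$ are uniformly bounded, so the integral of this expression over $\Omega$ is bounded independently of $w$. Summing over dyadic $w$, we see that for almost every $(s,r)$ one has $wF^w_{ij}(\tau)\to0$ along dyadic $w$, for all $i\neq j$.

At such a point, consider any locally uniform limit of the functions $z\mapsto(F(\tau+wz)-F(\tau))/w$ along dyadic $w\to0$. Its mixed derivatives are nonnegative measures that vanish on $(-2,2)^{D+1}$. It is therefore a sum of functions of one variable there. By Arzel\`a--Ascoli, $\Delta(\lambda w)/w\to0$ along dyadic $w$, uniformly for $\lambda\in[1/2,1]$.
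\end{proof}

\begin{lemma}\label{lem:local}
Let $j_0$ be as in Lemma \ref{lem:sp}. For almost every $(s,r)\in\Omega$ with $s\in S$ and $\partial_r\phi(s,r)>0$,
\[|\partial_r\Theta(s,r)|\leq C_m(j_0+j_2)s^{1-m}.\]
\end{lemma}

\begin{proof}
Fix such a point at which $\partial_r\Theta$ exists and Lemma \ref{lem:add} holds. Choose $b$ such that $B'(b,s)$ is an $s$-piece, and put
\[\mathcal V=\{X^s(x_{b'}-x_b):b'\in B'(b,s)\}.\]
We make the change of variables $\omega\mapsto X^r(e^{-x_b\cdot\xi}\omega)(X^s\xi)$. It sends $\cB_b(s,r)$ to the unit box $\cB=\{|\pi_j\omega|<1\text{ for all }j\}$. The boxes centered at $b'$ become $e^{v\cdot\xi}$ times those centered at $b$, where $v\in\mathcal V$ corresponds to $b'$. Let $\Gamma^*$ be the image of $\Gamma\wedge\cB_b(s,r)$, and for small fixed $w>0$ put $\Gamma^w=\Gamma^*+X^{-w}\cB$. Then
\begin{equation}\label{eq:incr}
\Theta(s,r)-\Theta(s,r+w)=[\cB:\Gamma^w].
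\end{equation}
In the rest of the proof, constants $C$ are independent of $w$.

First, we show that multiplication by $v\cdot\xi$ nearly preserves $\Gamma^w$. For a linear map $L$, put $\langle L\rangle=[L\Gamma^w:\Gamma^w]$. This quantity is subadditive under both sums and compositions. The definition of $\Delta$ says that $[\prod_j\pi_j\Gamma^w:\Gamma^w]=\Delta(w)$, so $\langle\pi_j\rangle\leq\Delta(w)$. The function $F$ is the same at $b'$, and $e^{v\cdot\xi}\cB$ is comparable to $\cB$. Hence also $\langle e^{v\cdot\xi}\pi_je^{-v\cdot\xi}\rangle\leq\Delta(w)$. The identity
\[v\cdot\xi=\sum_{j<D}\pi_{j+1}\big(e^{v\cdot\xi}\pi_je^{-v\cdot\xi}\big)\pi_j\]
now gives
\begin{equation}\label{eq:mult}
\langle v\cdot\xi\rangle\leq C\Delta(w)\qquad(v\in\mathcal V).
\end{equation}

Next, we decompose $\Gamma^w$ into one-dimensional parts. By \eqref{eq:regular}, we can successively choose $v_1,\dots,v_m\in\mathcal V$ with $|\det(v_1,\dots,v_m)|\approx1$. We use the variables $z_i=v_i\cdot\xi$, which changes norms by factors $\approx1$. Order the monomials $z^\beta$ by increasing degree, and within each degree by decreasing lexicographic order. This order $\prec$ is compatible with multiplication, and $z_1^j$ is the first monomial of degree $j$.

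Let $Q_\beta$ be the set of elements whose coefficients all lie in $\II=(-1,1)$, and whose coefficients preceding $z^\beta$ lie in $X^{-w}\II$. Let $H_\beta\subset\R$ be the set of $z^\beta$-coefficients of the elements of $\Gamma^w\wedge Q_\beta$. Then $[X^{-w}\II:H_\beta]=0$, and repeated use of \eqref{eq:chain} gives
\begin{equation}\label{eq:sum}
[\cB:\Gamma^w]=-\sum_\beta\ex|H_\beta|,\qquad-w\leq\ex|H_\beta|\leq0.
\end{equation}
Since $\Gamma\supset\cM(2)$, we have $\ex|H_\beta|=0$ when $|\beta|\geq3/s$.

We now find a part that is not too small. Let $p_\beta(w)=[U_\beta:X^{-w}\II]$, where $U_\beta$ is the set of $z^\beta$-coefficients of the elements of $\Gamma^*$. The elements of $\Gamma_b$ have moments $O(X^{-2})$ about $x_b$ in all orders greater than $j_2$. Using \eqref{eq:chain} and $\Gamma\supset\cM(2)$, we obtain
\[\phi(s,r+w)-\phi(s,r)\leq\sum_{|\beta|\leq j_2}p_\beta(w).\]
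Hence there is a first monomial $z^\alpha$ with $\limsup_{w\to0}p_\alpha(w)/w>0$, and $|\alpha|\leq j_2$. Fix $\lambda\in(0,1)$. Since $[\Gamma^*:Q_\alpha]\leq\sum_{\beta\prec\alpha}p_\beta(w)=o(w)$, there are $c'>0$ and arbitrarily small $w$ for which
\begin{equation}\label{eq:spread}
[H_\alpha:X^{-\lambda w}\II]\geq p_\alpha(\lambda w)-o(w)\geq c'\lambda w.
\end{equation}
We consider only these values of $w$.

Suppose that $z^\beta=z^\alpha z_1^{j_0}z^\gamma$ and $|\beta|\leq D$. Let $R$ be a sum of $n_0$ products of $j_0$ forms $v\cdot\xi$ with $v\in\mathcal V$, and let $\theta$ be its $z_1^{j_0}$-coefficient. Multiplication by $z^\gamma R$ maps $Q_\alpha$ essentially into $Q_\beta$. The $z^\beta$-coefficient of the product is $\theta$ times the original $z^\alpha$-coefficient, up to an error $\lessapprox X^{-w}$. By \eqref{eq:mult},
\begin{equation}\label{eq:dilate}
[\theta H_\alpha:H_\beta]\leq C\Delta(w).
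\end{equation}
The same holds for all $\theta$ in the $X^{-w}$-neighborhood $T$ of the set of these coefficients. The $z_1$-coefficient of $v\cdot\xi$ is a linear function of $v$ with norm $\approx1$. Thus \eqref{eq:regular} and Lemma \ref{lem:sp} give $|T|\approx1$.

For $\theta\in T$, take the largest part of $H_\alpha$ that is mapped into one translate of $H_\beta$, and subtract one of its elements. By \eqref{eq:dilate},
\[|\{g\in\Sigma_2H_\alpha:\theta g\in\Sigma_2H_\beta\}|\gtrapprox X^{-C\Delta(w)}|H_\alpha|.\]
By \eqref{eq:spread}, the $g\in\Sigma_2H_\alpha$ with $|g|<X^{-\lambda w}$ have measure $\lessapprox X^{-c'\lambda w}|H_\alpha|$. For small $w$ they can be discarded, because $\Delta(w)=o(w)$. By Fubini, there is $g$ with $|g|\geq X^{-\lambda w}$ such that $\theta g\in\Sigma_2H_\beta$ for a set of $\theta$ of measure $\gtrapprox X^{-C\Delta(w)}$. Therefore
\[\ex|H_\beta|\geq-\lambda w-C\Delta(w).\]

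At most $C_m(j_0+j_2)s^{1-m}$ monomials of degree less than $3/s$ are not divisible by $z^\alpha z_1^{j_0}$. Insert these bounds into \eqref{eq:incr} and \eqref{eq:sum}, and divide by $w$. The lemma follows on letting $w\to0$ and then $\lambda\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fill}]
Let $\chi=\min(\phi/c,1)$, with $c$ from Lemma \ref{lem:seed}. This function is $0$ on the lower side of $\Omega$ and $1$ on the upper side. Thus $\partial_r\chi\,dr$ is a probability measure for each $s$. Put
\[J(s)=\int_{h-\e}^{h+\e}\Theta\,\partial_r\chi\,dr.\]
Green's formula for Lipschitz functions gives
\[J(u)-J(u/\e)=\iint_\Omega(\partial_r\Theta\,\partial_s\chi-\partial_s\Theta\,\partial_r\chi)\leq\iint_\Omega|\partial_s\Theta|\,\partial_r\chi,\]
since $\partial_r\Theta\leq0\leq\partial_s\chi$. We use Lemma \ref{lem:local} when $s\in S$, together with \eqref{eq:trivial}. We also have $\Theta(u,h)\leq J(u)+C_m\e u^{-m}$ and $J(u/\e)\leq C_m\e u^{-m}$. Altogether,
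\[u^m\Theta(u,h)\leq C_m\Big(\e+(j_0+j_2)\frac u\e+\frac{|[0,u/\e]\setminus S|}u\Big).\]
By Proposition \ref{prop:flat}(iv), this is at most $\zeta$ if we first choose $\e$ small and then $u$ small. Neither choice depends on $D$, $h$, $B'$ or $\Gamma$.
\end{proof}

\section{Elimination of the transverse variables}\label{sec:elim}

We now allow the point masses to carry arbitrary weights. In Section \ref{sec:proof}, these will be monomials in $y_b$. Fix $n\geq2$ and put
\[\cN=\cM(2)\times\cM(1-3t/4)^{n-1}\subset E^n.\]

\begin{proposition}\label{prop:elim}
Let $\zeta>0$, and let $u>0$ be sufficiently small in terms of $\zeta,n,t,m,\kappa,S$. Let $D\geq3/u$, let $B'$ be a $u$-piece, and let $G\supset\cM(2)^n$ be an approximate group in $E^n$. Suppose that $[\{\hat b:b\in B'\}:G]=0$, where
\[\hat b=\big(c_1(b)e^{x_b\cdot\xi},\dots,c_n(b)e^{x_b\cdot\xi}\big),\qquad c_1(b)=1,\quad|c_l(b)|\leq1.\]
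Then, for $b\in B'$,
\[[\cB_b(u,1-t/2)\times\{0\}^{n-1}:G+\cN]\leq\zeta u^{-m}.\]
\end{proposition}

We shall construct small localized elements whose first component is not much smaller than the others.

\begin{definition}
A vector $\bh\in[0,2]^n$ is \emph{attained at scale $u$ on $B'$} if there are $\omega_b\in E^n$, for $b\in B'$, such that $[\{\omega_b\}:G]=0$, each component $\omega_{b,l}$ is $u$-localized at $b$, and $|\omega_{b,l}|+X^{-2}\approx X^{-h_l}$.
\end{definition}

A vector attained at one scale is attained at all smaller values of $u$. Inequalities between vectors are understood coordinatewise.

\begin{lemma}\label{lem:step}
Given $u_1,\zeta\in(0,1/4)$, there is $u\in(0,u_1)$, depending only on $u_1,\zeta,m,\kappa,S$, with the following property. Let $u_*\leq u$ and $D\geq3/u_*$, let $B'$ be a $u_*$-piece, and let $G\supset\cM(2)^n$ be an approximate group. Suppose that $\bh$ is attained at scale $u_1$ on $B'$, that $h_1\leq1$, and that $1\leq l\leq n$.
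\begin{itemize}
\item[(i)] If $h_l\leq3/2$ and $0\leq\sigma\leq1/4$, then some $\bh'\geq\bh$ with
\[h'_l\geq h_l+\sigma,\qquad h'_1\leq h_1+\sigma+\zeta\]
is attained at scale $u$ on a large subset of $B'$.
\item[(ii)] Suppose that $\bg$ is also attained at scale $u_1$ on $B'$, with $g_l\leq\min(h_l,3/2)$ and $g_1>h_1+\zeta$. Then some $\bh'\geq\min(\bg,\bh)$ with
\[h'_l=2,\qquad h'_1\leq h_1+\zeta\]
is attained at scale $u$ on a large subset of $B'$.
\end{itemize}
\end{lemma}

\begin{proof}
In this proof, $o(\cdot)$ refers to $u\to0$, with a rate depending only on $u_1,m,\kappa,S$. By Lemma \ref{lem:piece}, it suffices to treat points $b$ for which $B'(b,u)$ is a $u$-piece. Put
\[\cK(h)=\cM(h)\cap\big(\cB_b(u,(1-u/u_1)h)+\cM(2)\big),\qquad G_\bh=G\wedge\prod_i\cK(h_i),\]
and let $G_{\bh,i}$ be the $i$-th projection of $G_\bh$. By \eqref{eq:interp}, the elements $\omega_{b'}$ with $b'\in B'(b,u)$ lie essentially in $\prod_i\cK(h_i)$. Thus Proposition \ref{prop:fill} gives
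\begin{equation}\label{eq:lower}
[\cB_b(u,h_i):G_{\bh,i}]=o(u^{-m})\qquad\text{if }h_i\leq3/2.
\end{equation}
Comparing volumes of boxes, we also have, for all $i$ and $0\leq\sigma\leq1$,
\begin{gather}
[G_{\bh,i}:\cB_b(u,h_i)+\cM(2)]=o(u^{-m}),\label{eq:upper}\\
[\cB_b(u,h):\cM(h+\sigma)]=\sum_\alpha(\sigma-|\alpha|u)_+=\frac{\sigma^{m+1}+o(1)}{(m+1)!}\,u^{-m}.\label{eq:vol}
\end{gather}

For (i), these estimates show that, for small $u$,
\[[G_{\bh,1}:\cM(h_1+\sigma+\zeta)]>[G_{\bh,l}:\cM(h_l+\sigma)].\]
Hence there are two elements of $G_\bh$ whose $l$-th components lie in one translate of $\cM(h_l+\sigma)$, and whose first components differ by at least $X^{-h_1-\sigma-\zeta}$. Take their difference.

For (ii), apply \eqref{eq:upper} to $\bh$ and \eqref{eq:lower} to $\bg$. Since $g_l\leq h_l$, we get
\[[G_{\bh,l}:G_{\bg,l}]=o(u^{-m})<[G_{\bh,1}:\cM(h_1+\zeta)].\]
Hence some element of $\Sigma_2G_\bh$ has first component of norm at least $X^{-h_1-\zeta}$, and has the same $l$-th component as an element of $\Sigma_2G_\bg$. Take the difference of these two elements. Its $l$-th component vanishes. Its first component is $\gtrsim X^{-h_1-\zeta}$, because $g_1>h_1+\zeta$.

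In both cases we have found an element of $\Sigma_8G$ that is $u$-localized at $b$ and has the required bounds. Pigeonholing the sizes of its components gives $\bh'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:elim}]
Put $\e=t/(100n)$. We apply Lemma \ref{lem:step} repeatedly with parameter $\e^2$ in place of $\zeta$, each time passing to a large subset and a smaller scale. We keep track of an attained vector $\bh$ and a number $q$ such that $h_l\geq q$ for all $l\geq2$. After pigeonholing, the elements $\hat b$ provide a starting vector at scale $1/8$, with $h_1=q=0$.

Suppose that $q<1-3t/4$. Part (i), with $l=1$, gives $\bg\geq\bh$ with
\[h_1+\e+3\e^2\leq g_1\leq h_1+\e+4\e^2.\]
We consider two cases. If $g_l\geq q+\e$ for all $l\geq2$, replace $(\bh,q)$ by $(\bg,q+\e)$. This increases $h_1-q$ by at most $4\e^2$.

Otherwise, $h_l\leq g_l<q+\e$ for some $l\geq2$. Part (i), applied to $\bh$ with this $l$, gives $\bh'\geq\bh$ with $h'_l\geq q+\e$ and $h'_1\leq h_1+\e+\e^2$. Part (ii), applied to $\bh'$ and $\bg$, then gives $\bh''\geq\bh$ with $h''_l=2$ and $h''_1\leq h_1+2\e$. Replace $\bh$ by $\bh''$ and keep $q$.

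The first case occurs at most $1/\e+1$ times. The vectors increase, so the second case occurs at most once for each $l$. Thus all first coordinates that arise are at most $1-3t/4+10n\e\leq1-t/2$, and the hypotheses of the lemma hold throughout. The process ends with an attained vector satisfying
\[h_1\leq1-t/2,\qquad h_l\geq1-3t/4\quad(l\geq2).\]
Since the number of steps is bounded, this vector is attained at a scale depending only on $n,t,m,\kappa,S$.

Let $\Gamma$ be the first projection of $G\wedge(\cM(0)\times\cM(1-3t/4)^{n-1})$. For small $u$, Proposition \ref{prop:fill} gives $[\cB_b(u,h_1):\Gamma]\leq\zeta u^{-m}$. Since $\Gamma\times\{0\}^{n-1}\subset\Sigma_2(G+\cN)$, the proposition follows.
\end{proof}

\section{Distances modulo one}\label{sec:proof}

In this section we prove Theorem \ref{thm:dense}. Write $\bar a$ for the orthogonal projection of $a$ to $V$. We first show that $A$ does not lie near an algebraic hypersurface of $V$.

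\begin{lemma}\label{lem:zariski}
Let $R$ be a polynomial on $V$ of degree at most $j$ whose largest coefficient has size $\approx1$. Then $|R(\bar a)|\gtrapprox1$ for some $a\in A$ with $|a|\leq j$.
\end{lemma}

\begin{proof}
We use induction on $j$. If $|R(0)|\approx1$, take $a=0$. Otherwise the inductive hypothesis, applied to a partial derivative, gives $a\in A$ with $|a|\leq j-1$ and $|\nabla R(\bar a)|\approx1$. Let $s\in S$, and let $w<s$ be small. By \eqref{eq:regular}, there is $a'\in A(a,s)$ with $|\nabla R(\bar a)\cdot(a'-a)|\gtrapprox X^{-s-w}$. The quadratic Taylor remainder is $\lessapprox X^{-2s}$, so $|R(\bar a')-R(\bar a)|\gtrapprox X^{-s-w}$. Thus the maximum of $|R(\bar a)|$ over $a\in A$ with $|a|\leq j$ is $\gtrapprox X^{-2s}$. Let $s\to0$ in $S$.
\end{proof}

Let $E_r$ be the space of polynomials of degree at most $r$ in $\xi_1,\dots,\xi_m$. For $\omega\in E_r$, put
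\[\Phi_\omega(z)=\omega(-\partial_1,\dots,-\partial_m)|z|,\qquad z\in\R^d\setminus\{0\}.\]
Write $\nabla_V$ for the gradient along $V$. The next lemma is where the strict inequality $m<m'$ is used.

\begin{lemma}\label{lem:position}
Suppose that $dK<\dim E_r$. There are $a_1,a_2,\ldots\in A$ with $|\bar a_i|\approx1$ and the following property. For any $i_1<\dots<i_K$ there are unit vectors $\omega_1,\dots,\omega_K\in E_r$ such that
\begin{equation}\label{eq:triangular}
\nabla_V\Phi_{\omega_j}(\bar a_{i_l})=0\quad(l<j),\qquad|\nabla_V\Phi_{\omega_j}(\bar a_{i_j})|\approx1.
\end{equation}
\end{lemma}

\begin{proof}
On $V$, we have
\[\partial_{m'}\Phi_\omega(z)=z_{m'}\,\omega(-\partial)|z|^{-1}=R_\omega(z)|z|^{-2r-1},\]
where $R_\omega$ is a polynomial depending linearly on $\omega$. The map $\omega\mapsto R_\omega$ is injective. Indeed, if $\omega\neq0$ has degree $j$, then $|z|^{2j+1}\omega(-\partial)|z|^{-1}$ is a polynomial congruent modulo $|z|^2$ to a nonzero multiple of $(\pi_j\omega)(z_1,\dots,z_m)$. The latter does not involve $z_{m'}$, so it is not divisible by $|z|^2$.

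Suppose that $a_1,\dots,a_{i-1}$ have been chosen. For each set $J$ of fewer than $K$ earlier indices, a dimension count gives a unit vector $\omega_J\in E_r$ with $\nabla_V\Phi_{\omega_J}(\bar a_l)=0$ for $l\in J$. Obtain $a_i$ by applying Lemma \ref{lem:zariski} to $|z|^2\prod_JR_{\omega_J}(z)$. All factors are bounded at $\bar a_i$, so each has size $\approx1$ there. Then \eqref{eq:triangular} holds with $\omega_j=\omega_{\{i_1,\dots,i_{j-1}\}}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
Suppose that the theorem fails, and take the configuration of Proposition \ref{prop:flat}. Fix $s\in S$ with $s\leq t/8$. Fix $w\in(0,s)$ small enough for \eqref{eq:regular} to apply to $A$ at scale $s$, and put $\eta=s+w$. Let $n$ be the number of multi-indices $\beta$ in $d-m$ variables with $|\beta|\leq2/t$, listed with $\beta=0$ first. For small $u$, put
\[D=\lceil3/u\rceil,\qquad r=\lfloor t/(4u)\rfloor,\qquad K=\lfloor r^m/(d\,m!)\rfloor.\]
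Then $dK<\dim E_r$, and $K$ is comparable to $u^{-m}$. We can therefore fix $\zeta$, and then $u$, so that Proposition \ref{prop:elim} applies and
\begin{equation}\label{eq:choice}
1+\zeta u^{-m}<K\kappa w/2.
\end{equation}

First, we linearize the distance function. For $b\in B(0,u)$, put
\[\hat b=\big((X^ty_b)^\beta e^{x_b\cdot\xi}\big)_{|\beta|\leq2/t}\in E^n=\R^N,\]
and let $\tilde b$ be a nearest point of $X^{-2}\Z^N$. For $|a|\approx1$, define a linear functional on $E^n$ by
\[\ell_a(\omega)=\sum_\beta\frac{X^{1-t|\beta|}}{\beta!}\,\omega_\beta(\partial_x)\partial_y^\beta|a-(x,y)|\Big|_{(x,y)=0}.\]
Here and below, $o(1)$ refers to $X\to\infty$. By Taylor's theorem,
\begin{equation}\label{eq:taylor}
\ell_a(\tilde b)=X|a-b|+o(1),\qquad\sup_{\cN}|\ell_a|=o(1).
\end{equation}
We identify $E$ with $E\times\{0\}^{n-1}$, on which $\ell_a(\omega)=X\Phi_\omega(a)$. Apply Lemma \ref{lem:group} to obtain a $u$-piece $B'$, an approximate group $G$, an integer $p$ and a random sum $Z$. By Proposition \ref{prop:elim},
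\begin{equation}\label{eq:full}
[\cB_0(u,1-t/2):G+\cN]\leq\zeta u^{-m}.
\end{equation}

Next, we use the missing interval. Expanding a smooth bump function supported in $I+\Z$ in a Fourier series, we find $q_0,c_0>0$, depending only on $I$, with the following property. Every probability measure on $\R/\Z$ that gives no mass to $I$ has a Fourier coefficient of modulus at least $c_0$ at some frequency $1\leq q\leq q_0$. Put $c=(c_0/2)^{2p}$ and $K'=\lceil4K/c\rceil$. Let $\mu_i$ be the uniform probability measure on $A(a_i,s)$, with $a_i$ from Lemma \ref{lem:position}.

Apply the preceding property to the law of $X|a-b|$, where $a$ has law $\mu=\frac1{K'}\sum_{i\leq K'}\mu_i$ and $b$ is uniform in $B'$. For the resulting $q$, put
\[M_i(\omega)=\int e(q\ell_a(\omega))\,d\mu_i(a).\]
By \eqref{eq:taylor} and H\"older's inequality,
\[\mathbb E\,\frac1{K'}\sum_{i\leq K'}M_i(Z)=\int\big|\mathbb E_b\,e(q\ell_a(\tilde b))\big|^{2p}\,d\mu(a)\geq c.\]
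Thus, with probability at least $c/2$, at least $K$ of the numbers $|M_i(Z)|$ are at least $c/4$. So there are $i_1<\dots<i_K$ such that, with probability $\gtrsim1$, one has $|M_{i_l}(Z)|\geq c/4$ for all $l$. Let $\cZ\subset\Sigma_pG$ be the set of these values of $Z$. By \eqref{eq:taylor},
\begin{equation}\label{eq:big}
|M_{i_l}|\geq c/8\quad\text{on }\cZ+\cN\qquad(1\leq l\leq K).
\end{equation}
Lemma \ref{lem:group}(ii) gives $\#\cZ\gtrapprox X^{2N-1}|G|$. A translate of $\cN$ contains $\lessapprox X^{2N}|G\wedge\cN|$ points of $\cZ$. Hence
\[|\cZ+\cN|\gtrapprox X^{-1}\frac{|G|\,|\cN|}{|G\wedge\cN|}\approx X^{-1}|G+\cN|.\]

Take $\omega_1,\dots,\omega_K$ as in \eqref{eq:triangular}. Let $Y=\sum_j\sigma_j\omega_j$, where the $\sigma_j$ are independent and uniform in $[-X^{\eta-1},X^{\eta-1}]$. Since $\eta+ru\leq t/2$, the vector $Y$ lies in a bounded dilate of $\cB_0(u,1-t/2)$. The function $\omega\mapsto\mathbb P(\omega+Y\in\cZ+\cN)$ has integral $|\cZ+\cN|$. By \eqref{eq:full}, it vanishes outside a set of measure $\lessapprox X^{\zeta u^{-m}}|G+\cN|$. Therefore some $\omega^0\in E^n$ satisfies
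\begin{equation}\label{eq:problower}
\mathbb P(\omega^0+Y\in\cZ+\cN)\gtrapprox X^{-1-\zeta u^{-m}}.
\end{equation}

Finally, we bound this probability from above. Since $\eta<\min(2s,t)$, for $a\in A(a_{i_l},s)$ we have
\[X\sigma_j\Phi_{\omega_j}(a)=X\sigma_j\big(\Phi_{\omega_j}(\bar a_{i_l})+\nabla_V\Phi_{\omega_j}(\bar a_{i_l})\cdot(a-a_{i_l})\big)+o(1).\]
By \eqref{eq:triangular}, the main term is constant in $a$ when $j>l$. Thus $|M_{i_l}(\omega^0+Y)|=U_l+o(1)$, where
\[U_l=\Big|\int\psi_l(a)\,e(qX\sigma_l\,\theta_l\cdot a)\,d\mu_{i_l}(a)\Big|.\]
Here $\theta_l\in V$ has norm $\approx1$, and the unimodular function $\psi_l$ depends only on $\sigma_1,\dots,\sigma_{l-1}$. Integrate in $\sigma_l$, and apply \eqref{eq:regular} to slabs of width $X^{-s-w/2}$. This gives
\[\mathbb E_{\sigma_l}U_l^2\lesssim\iint\min\Big(1,\frac1{X^\eta|\theta_l\cdot(a-a')|}\Big)\,d\mu_{i_l}(a)\,d\mu_{i_l}(a')\lessapprox X^{-\kappa w/2}.\]
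We now use Chebyshev's inequality in $\sigma_K,\sigma_{K-1},\dots,\sigma_1$, in this order. Together with \eqref{eq:big}, it yields
\[\mathbb P(\omega^0+Y\in\cZ+\cN)\lessapprox X^{-K\kappa w/2}.\]
This contradicts \eqref{eq:problower} and \eqref{eq:choice}, and the theorem is proved.
\end{proof}

\section{A positive definite function in three dimensions}\label{sec:three}

The method of \cite{Kon,GM} uses the Fourier transforms of spheres of integer radius. In $\R^3$ it produces a sine series, which cannot be negative throughout $[\delta,1-\delta]$. We avoid this obstruction by perturbing the radii.

\begin{proof}[Proof of Theorem \ref{thm:three}]
Let $\varphi$ be a fixed real, even, smooth function with integral $1$, supported in $(-1/2,1/2)$. Put $c_j=\widehat\varphi(\delta j)^2\geq0$. By Poisson summation, $1+2\sum_{j\geq1}c_j\cos(2\pi jr)$ and its derivative vanish when $\|r\|\geq\delta$. For such $r$,
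\begin{equation}\label{eq:series}
\sum_{j\geq1}c_j\cos(2\pi jr)=-\frac12,\qquad\sum_{j\geq1}jc_j\sin(2\pi jr)=0.
\end{equation}
Let $\theta=1/(8X)$, and define
\[\Psi(r)=\sum_{j\geq1}c_j\,\frac{(j+1)\sin(2\pi(j+\theta)r)+(j-1)\sin(2\pi(j-\theta)r)}r.\]
For $\lambda>0$, the function $\sin(2\pi\lambda|z|)/|z|$ is the Fourier transform of a positive measure on a sphere in $\R^3$. Hence $\Psi(|z|)$ is positive definite. Moreover, $\Psi(0)\lesssim\sum_jj^2c_j\lesssim\delta^{-3}$. If $\|r\|\geq\delta$ and $0<r\leq2X$, the addition formula and \eqref{eq:series} give
\[\Psi(r)=-\frac{\sin(2\pi\theta r)}r\leq-\frac1{2X}.\]
Let $P$ be a set realizing $N=N_3(X,\delta)$. Then
\[0\leq\sum_{a,a'\in P}\Psi(|a-a'|)\leq N\Psi(0)-\frac{N(N-1)}{2X}.\]
Thus $N\leq1+2X\Psi(0)\lesssim\delta^{-3}X$.
\end{proof}

\end{document}
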